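# Square roots of invariants and homological projective duality for the spinor 15-fold, Gr(3,6) and the Cayley plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homological projective duals of OG₊(6,12) and Gr(3,6) are weakly crepant categorical resolutions of the double covers branched along their invariant quartics. We also prove that the dual of the Cayley plane is such a resolution of the Cartan cubic. Consequently, the Calabi–Yau categories of the general quartic double fivefold and the general cubic sevenfold are those of linear sections of homogeneous spaces.

## 1. The problem and the result

Kuznetsov's homological projective duality (HPD) attaches a category 𝒞 to a variety X ⊂ ℙ(V) with a Lefschetz decomposition. This category controls the derived categories of all linear sections of X. It exists for formal reasons, and the problem is to identify it geometrically.

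We work over ℂ with the following homogeneous varieties, in their minimal embeddings. Put n = dim X, N = dim V and P = ℙ(V\*), and write ω_X = 𝒪(−m). The dual variety of X is a hypersurface Z = {q = 0} ⊂ P of degree δ, with singular locus Σ. The integer d is explained in §2.

| X | G | n | m | d | δ | codim_P Σ |
|---|---|---|---|---|---|---|
| Gr(3,6) | SL₆ | 9 | 6 | 2 | 4 | 5 |
| OG₊(6,12) | Spin₁₂ | 15 | 10 | 2 | 4 | 7 |
| Cayley plane E₆/P₁ | E₆ | 16 | 12 | 3 | 3 | 10 |
| Gr(2,2d), d ≥ 3 | SL_{2d} | 4d−4 | 2d | d | d | 6 |

In rows 1 and 2, let **Y be the double cover of P branched along Z**. In rows 3 and 4, let **Y = Z**.

**Theorem.** Let 𝒞 be the HP dual of X with respect to the Lefschetz decomposition (1) below, whose blocks are 𝒜_k.

1. There are P-linear functors Φ: Perf(Y) → 𝒞 and Ψ: 𝒞 → Dᵇ(Y) such that ΨΦ ≅ id and Φ is both left and right adjoint to Ψ. That is, 𝒞 is a weakly crepant categorical resolution of Y in the sense of [K3].
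2. Over P° = P ∖ Σ, these functors are inverse equivalences.
3. Let L ⊂ V\* have dimension l, with ℙ(L) ∩ Σ = ∅. Suppose X_L = X ∩ ℙ(L^⊥) and Y_L = Y ×_P ℙ(L) have the expected dimensions. Then there is a category 𝒦_L with

$$\mathrm{Perf}(X_L)=\langle \mathcal K_L,\mathcal A_l(1),\dots,\mathcal A_{m-1}(m-l)\rangle,$$

$$\mathrm{Perf}(Y_L)=\langle \mathcal O(d-l),\dots,\mathcal O(-1),\mathcal K_L\rangle .$$

The list of line bundles is empty if l ≤ d.

**Corollary.**

- (a) The Calabi–Yau category of a general quartic double fivefold is equivalent to the orthogonal of 12 exceptional bundles on a smooth ninefold linear section of OG₊(6,12).
- (b) The Calabi–Yau category of a general cubic sevenfold is equivalent to the orthogonal of 6 exceptional bundles on a smooth sevenfold linear section of the Cayley plane.
- (c) Smooth hyperplane sections of Gr(3,6) and OG₊(6,12) have full exceptional collections, of lengths 18 and 30.

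### Previous results

- Kuznetsov identified the HP duals of Gr(2,r) for r ≤ 7, OG₊(5,10), LG(3,6) and the G₂-Grassmannian.
- Segal–Thomas [ST] and Rennemo–Segal [RS] treated higher Pfaffian cases.
- Deliu [D] proposed and studied the quartic double cover as the dual of Gr(3,6).
- Iliev and Manivel [IM1, IM2] found the pairs of varieties in (a) and (b), and suggested that HPD should relate them.
- Full Lefschetz collections on the varieties in rows 1–3 were constructed in [F, KS, BFS, FM].
- Belmans–Kuznetsov–Smirnov [BKS] described the smooth hyperplane section of the Cayley plane. This amounts to the vanishing of 𝒞 away from Z in row 3.

**The new results are rows 1–3 of the Theorem and the equivalences (a) and (b).** I know of no earlier complete proof of these, although I am recalling the literature without access to it. Row 4 overlaps with the Pfaffian results above, and is included because the same proof covers it. The resolution is categorical: I do not claim that along Σ it is given by an ordinary sheaf of algebras.

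### Outline

Abuaf [A] constructs an equivariant operator depending quadratically on p ∈ V\*. Invariant theory forces its square to be a multiple of q(p). The space on which it acts therefore becomes a sheaf on the double cover, which he restricts to linear sections.

We build an object ℰ_p on the hyperplane section X_p from the residual category of X. In rows 1 and 2 it carries a similar operator, whose square is a multiple of q(p) by the same invariance argument. The resulting sheaf on the double cover is the kernel of the duality. The remaining work is to show that ℰ_p generates and that the multiple of q is nonzero. Both follow from a Hodge-theoretic argument on a pencil. In §7 we recover Abuaf's 6×6 matrix from our operator.

## 2. Conventions and quoted results

All functors are derived, and all categories carry their standard enhancements. D(−) denotes the unbounded quasi-coherent derived category. In ⟨𝒰,𝒱⟩ we have RHom(𝒱,𝒰) = 0. Left mutation is denoted by 𝕃.

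**(F1) Orbits** (see [SK, LM]). The form q generates the ring of G-invariants. Both P ∖ Z and Z ∖ Σ are single G-orbits. The numerical data are as in the table.

**(F2) Lefschetz collections.** There is an exceptional collection of homogeneous bundles generating a category 𝒜, and a subcollection with one object fewer generating ℬ, such that

$$D^b(X)=\langle \mathcal A_0,\mathcal A_1(1),\dots,\mathcal A_{m-1}(m-1)\rangle,\qquad 
\mathcal A_k=\begin{cases}\mathcal A&k<d,\\ \mathcal B&k\ge d.\end{cases}\tag{1}$$

In the four rows, ℬ has 3, 3, 2 and d−1 generators. The references are, respectively, [F, KS], [BFS], [FM] and [K2].

**(F3) Residual categories.** Put ℛ = ⟨ℬ(1),…,ℬ(m)⟩^⊥. The functor τ(F) = 𝕃_{ℬ(1)}(F(1)) is an autoequivalence of ℛ, and τᵐ ≅ S_ℛ⁻¹[n], where S_ℛ is the Serre functor [KS]. In rows 3 and 4, ℛ is generated by completely orthogonal exceptional objects ([BKS] and [KS], respectively).

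**(F4) The HPD theorem** ([K1], in the categorical form of [P]). Let H ⊂ X × P be the universal hyperplane section, with projections ρ to X and π to P. Then 𝒞 is defined by

$$D^b(H)=\langle\mathcal C,\ \mathcal A_1(1)\boxtimes D^b(P),\dots,\mathcal A_{m-1}(m-1)\boxtimes D^b(P)\rangle .$$

This decomposition base changes along S → P and defines 𝒞_S ⊂ Perf(H_S).

Let γ\* and α\* be the left adjoints of the inclusions 𝒞 ⊂ Dᵇ(H) and 𝒜 ⊂ Dᵇ(X). Put 𝔞_k = 𝒜_k ∩ 𝒜_{k+1}^⊥, with 𝒜_k = 0 for k ≥ m, and put 𝔞′_k = α\*(𝔞_k(k+1)). The dual Lefschetz blocks are

$$\mathcal C^k=\gamma^*\rho^*\langle\mathfrak a'_0,\dots,\mathfrak a'_{N-k-2}\rangle .$$

If X_L has the expected dimension, then the first decomposition in part 3 of the Theorem holds, and

$$\mathcal C_{\mathbb P(L)}=\langle\dots,\mathcal C^{N-l+1}(-2),\ \mathcal C^{N-l}(-1),\ \mathcal K_L\rangle. \tag{2}$$

**Notation.** For objects on H_S, write [E,F] = π_\*Rℋom(E,F) ∈ D(S). We omit ρ\* and π\* from the notation. Since H is a divisor of bidegree (1,1), for E, F ∈ Dᵇ(X) there is a triangle

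$$\mathrm{RHom}(E(1),F)\otimes\mathcal O_P(-1)\to \mathrm{RHom}(E,F)\otimes\mathcal O_P\to[E,F].\tag{3}$$

## 3. The residual objects

Mutate the extra generator of 𝒜 so that 𝒜 = ⟨ℬ,Q⟩. By (1) and Serre duality, Q ∈ ℛ. Put R_k = τᵏQ. For k ≥ 1 we have

$$R_k=\mathbb L_{\mathcal B(1)}\cdots\mathbb L_{\mathcal B(k)}(Q(k)).$$

Mutating (1) gives

$$D^b(X)=\langle\mathcal B,R_0,\dots,R_{d-1},\mathcal B(1),\dots,\mathcal B(m-1)\rangle. \tag{4}$$

Hence ℛ = ⟨R₀,…,R_{d−1}⟩. The same mutations show that

$$\mathcal D:=\langle\mathcal A_1(1),\dots,\mathcal A_{m-1}(m-1)\rangle=\langle R_1,\dots,R_{d-1},\mathcal B(1),\dots,\mathcal B(m-1)\rangle .$$

Thus 𝒞 consists of the F ∈ Dᵇ(H) with [𝒟,F] = 0.

**Lemma 1.** The objects R₀,…,R_{d−1} are completely orthogonal, and R_d ≅ R₀[e] with e = dn/m.

*Proof.* Since τ is an autoequivalence, any d consecutive R_k form a full exceptional collection of ℛ. In rows 3 and 4, (F3) says that ℛ is the derived category of d points, so orthogonality follows.

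Suppose d = 2, and write ∼ for isomorphism up to shift. From ℛ = ⟨R₀,R₁⟩ = ⟨R₁,R₂⟩ we get S_ℛ⁻¹R₀ ∼ R₂. By (F3), R_m ∼ R₂, and so

$$R_{m-2}\sim R_0,\qquad m-2\in\{4,8\}.\tag{5}$$

Let w be the total dimension of RHom(R_k,R_{k+1}), which is independent of k. There are mutation triangles

$$R_{k-1}[s_k]\to \mathrm{RHom}(R_k,R_{k+1})\otimes R_k\to R_{k+1}.$$

The total dimensions a_k of RHom(R₀,R_k) therefore satisfy a₀ = 1, a₁ = w and a_{k+1} ≥ w·a_k − a_{k−1}. If w ≥ 2, they increase strictly, contradicting (5).

If w = 1, consider the triangle for k = 1. Its first arrow is nonzero, since R₂ is indecomposable. Applying RHom(R₀,−) gives RHom(R₀,R₂) = 0, so R₀ ∼ R₃. As 3 is coprime to m−2, (5) gives R₀ ∼ R₁, which is impossible. Hence w = 0.

In every row, then, ℛ is the derived category of d points. The exceptional object R_d is not a shift of any of R₁,…,R_{d−1}, so R_d ≅ R₀[e] for some e. The Serre functor fixes R₀, so R_m ≅ R₀[n]. Since d divides m, we get em/d = n. ∎

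Put **ε = 2d − 1 − e**. The table gives ε = 0 in rows 1 and 2, and ε = 1 in rows 3 and 4.

## 4. The kernel and the square root

Define

$$\mathcal E=\gamma^*\rho^*Q\in\mathcal C,\qquad \Lambda=[\mathcal E,\mathcal E].$$

Then Λ is an associative algebra object in D(P).

**Proposition 2.** The unit of Λ fits into a triangle

$$\mathcal O_P\to\Lambda\to\mathcal O_P(-d)[\varepsilon].$$

*Proof.* Since R_b ∈ ℬ(1)^⊥, we have RHom(R_a(1),R_b) = RHom(R_{a+1},R_b). By (3) and Lemma 1, the only nonzero [R_a,R_b] with 0 ≤ a,b < d are

$$[R_a,R_a]=\mathcal O,\qquad [R_a,R_{a+1}]=\mathcal O(-1)[1],\qquad [R_{d-1},R_0]=\mathcal O(-1)[1-e].\tag{6}$$

This is a relative form of a computation in [BKS]. By (3), we also have [ℬ(k),R_a] = 0 for 1 ≤ k ≤ m−1.

Set E_d = R₀. For k = d−1,…,1, define

$$M_k=[R_k,E_{k+1}],\qquad E_k=\mathrm{Cone}(M_k\otimes R_k\to E_{k+1}).$$

By (6) and descending induction, [R_a,E_k] = 0 for k ≤ a < d. Hence E₁ ∈ 𝒞. The cone of R₀ → E₁ is an iterated extension of the objects M_k ⊗ R_k[1] with 1 ≤ k < d. Therefore E₁ = ℰ and Λ ≅ [R₀,ℰ].

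We have M_{d−1} = 𝒪(−1)[1−e]. For 1 ≤ k ≤ d−2, the only factor of E_{k+1} not killed by [R_k,−] is M_{k+1} ⊗ R_{k+1}[1]. Thus M_k = M_{k+1}(−1)[2], and so

$$M_1=\mathcal O(1-d)[2d-3-e].$$

Finally, apply [R₀,−] to R₀ → ℰ. This gives the unit 𝒪 → Λ. Only the factor M₁ ⊗ R₁[1] contributes to its cone, which is therefore M₁(−1)[2] = 𝒪(−d)[ε]. ∎

**Proposition 3.** There is a constant c ∈ ℂ with the following property.

- If ε = 0, then Λ = 𝒪 ⊕ 𝒪(−2)·t with **t² = cq**.
- If ε = 1, then Λ is the cone of cq: 𝒪(−d) → 𝒪, and its unit is the natural map from 𝒪.

*Proof.* If ε = 0, then Λ is a locally free algebra of rank two. Its trace-zero part is a complement to the unit, isomorphic to 𝒪(−2). By Cayley–Hamilton, multiplication on this part is given by a quartic form f. The zero scheme of f is the discriminant scheme of Λ.

If ε = 1, Proposition 2 presents Λ as the cone of a form f of degree d, and ℋ⁰(Λ) = 𝒪/(f).

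The object Q and the decomposition defining 𝒞 are G-invariant. Hence g\*Λ ≅ Λ as algebras for every g ∈ G. In both cases, the zero scheme of f is therefore G-invariant. Since G has no nontrivial characters, f is invariant. It has degree δ, so f = cq by (F1). ∎

We show that c ≠ 0 in §6.

## 5. Generation

Let S be an open subset of P or a line in P, and let j: H_S → X × S be the inclusion. Put 𝒩 = 𝒪(1,1) restricted to H_S.

Call F ∈ D(H_S) **null** if [R₀,F] = 0 and [𝒟,F] = 0. By the construction of ℰ, this is equivalent to [ℰ,F] = 0 and [𝒟,F] = 0.

**Lemma 4.** If F is null, then:

- (i) RHom(F, j\*j_\*F ⊗ 𝒩⁻ᵃ) = 0 for 0 ≤ a ≤ m−2;
- (ii) RHom(F, ℰ ⊗ 𝒪_S(a)) = 0 for all a.

*Proof.* By (4), j_\*F is a finite iterated extension of objects b ⊠ M, with b ∈ ℬ and M ∈ D(S). Duality for the divisor H_S gives

$$\mathrm{RHom}(F,j^*F')=\mathrm{RHom}(j_*F,F'(-1,-1))[1]$$

for all F′ ∈ D(X × S).

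Statement (i) now follows from RHom(ℬ,ℬ(−a−1)) = 0. For (ii), recall that ℰ is built from objects j\*(R_k ⊠ M), and that RHom(ℬ,R_k(−1)) = 0. ∎

**Proposition 5.** Let p ∈ P°. If F ∈ D(X_p) is right orthogonal to the restrictions of R₀ and 𝒟, then F = 0.

*Proof.* The statement is G-invariant. By (F1), it suffices to prove it for one point of P ∖ Z and one point of Z ∖ Σ.

Choose a general line T ⊂ P. It is a Lefschetz pencil with δ nodal members, which lie over points of Z ∖ Σ. Let X₁ be a smooth member and X₂ the base locus. Then W = H_T is the blow-up of X along X₂. It is smooth and projective of dimension n, with ω_W = 𝒪(1−m,−1).

*Step 1: a bound on Hodge numbers.* Let v₁ and v₂ be the dimensions of the vanishing cohomology of X₁ and X₂. Computing the Euler characteristic of W in two ways gives

$$\chi_{\rm top}(X)+\chi_{\rm top}(X_2)=2\chi_{\rm top}(X_1)+(-1)^n\delta .$$

By weak Lefschetz and Poincaré duality, this becomes

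$$\delta=v_2+2v_1+b_n(X)-b_{n-2}(X).$$

Hard Lefschetz then gives v₂ ≤ δ.

All cohomology of X is of type (a,a). By the blow-up formula, the off-diagonal Hodge numbers of W therefore sum to at most v₂.

Put κ = 2m−2−n. In the four rows κ equals 1, 3, 6 and 2, so κ ≠ 0. Hodge symmetry gives

$$\sum_{a-b=\kappa}h^a(W,\Omega_W^b)\le\delta/2 .$$

Let Δ be the diagonal embedding of W. The Hochschild–Kostant–Rosenberg isomorphism gives

$$\mathrm{Ext}^{2m-2}(\Delta_*\mathcal O_W,\Delta_*\omega_W)\cong\bigoplus_{a+b=2m-2}H^a(W,\Omega_W^{n-b}).\tag{7}$$

This space therefore has dimension at most δ/2.

*Step 2: a natural transformation that vanishes.* The functor j\*j_\* has Fourier–Mukai kernel the restriction to W × W of the structure sheaf of the diagonal of X × T. This kernel has two cohomology sheaves: Δ_\*𝒪 in degree 0 and Δ_\*𝒩⁻¹ in degree −1. Its truncation triangle defines a morphism

$$\theta:\Delta_*\mathcal O\to\Delta_*\mathcal N^{-1}[2],$$

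which is the global form of Eisenbud's operator. For every F′ ∈ D(W), it induces a triangle

$$j^*j_*F'\to F'\xrightarrow{\ \theta\ }F'\otimes\mathcal N^{-1}[2].\tag{8}$$

Composing twists of θ gives θ^{m−1}: Δ_\*𝒪 → Δ_\*𝒩^{1−m}[2m−2]. Since 𝒩^{1−m} ⊗ 𝒪_T(m−2) = ω_W, the rule s ↦ s·θ^{m−1} is a linear map from H⁰(T,𝒪(m−2)) to the space (7). Its kernel has codimension at most δ/2.

In every row δ ≤ m−1. So the sections vanishing at all δ points of T ∩ Z form a subspace of codimension exactly δ. Hence there is a section s with

$$s\cdot\theta^{m-1}=0\tag{9}$$

that is nonzero at some point of T ∩ Z. It is also nonzero at some point of T ∖ Z. Let p be either of these two points.

*Step 3: conclusion.* Let F be as in the statement, and let F′ be its pushforward to W. Then F′ is null. By Lemma 4(i) and the twists of (8), composition with θ^{m−1} is an isomorphism

$$\mathrm{Hom}(F',F')\xrightarrow{\ \sim\ }\mathrm{Hom}(F',F'\otimes\mathcal N^{1-m}[2m-2]).$$

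Since s(p) ≠ 0, multiplication by s is an isomorphism F′ ⊗ 𝒩^{1−m} → F′ ⊗ ω_W. Now (9) forces the identity of F′ to vanish. Thus F = 0. ∎

This argument is inspired by Kuznetsov's use of Hochschild homology to constrain Calabi–Yau subcategories. Here we do not need the null objects to form an admissible subcategory.

## 6. Proof of the Theorem

### The constant c is nonzero

Take p ∉ Z. By Proposition 5 and Neeman's theorem on compact generators, ℰ_p and the restriction of 𝒟 generate Perf(X_p) as a thick subcategory. Projecting to 𝒞_p shows that ℰ_p thickly generates 𝒞_p. Hence

$$\mathcal C_p\simeq\mathrm{Perf}(\Lambda_p),$$

where Λ_p = RHom(ℰ_p,ℰ_p) is the derived fibre of Λ at p.

The category 𝒞_p is admissible in the derived category of the smooth projective variety X_p. So Λ_p is a smooth and proper dg algebra [O]. Over such an algebra, every module with finite-dimensional total cohomology is perfect [TV]. In particular, its total self-Ext is finite-dimensional.

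Suppose c = 0. By Proposition 3, H\*(Λ_p) = ℂ[η]/(η²), with η in degree −ε. The one-dimensional simple module k then fits into a triangle

$$k[\varepsilon]\to\Lambda_p\to k .$$

Applying RHom(−,k) gives Ext^{a+1}(k,k) ≅ Ext^{a−ε}(k,k) for all a ≥ 0. Thus Ext^{r(1+ε)}(k,k) ≠ 0 for every r ≥ 0, a contradiction.

Therefore c ≠ 0. By Proposition 3, Λ is concentrated in degree zero and

$$\Lambda\cong\nu_*\mathcal O_Y$$

as algebras, where ν: Y → P is the natural finite map.

### Part 1

Since ν is affine, the category of Λ-modules in D(P) is D(Y). We obtain a P-linear adjoint pair

$$\Phi=(-)\otimes_\Lambda\mathcal E:\ D(Y)\rightleftarrows D(H)\ :\Psi=[\mathcal E,-].$$

Both functors preserve colimits, because ℰ is perfect. The unit id → ΨΦ is an isomorphism on the generators 𝒪_Y(a), and hence on all of D(Y).

The objects 𝒪_Y(a) thickly generate Perf(Y), and Φ(𝒪_Y(a)) = ℰ ⊗ 𝒪_P(a). So Φ maps Perf(Y) into 𝒞. Since π is proper and ν is finite, Ψ maps 𝒞 into Dᵇ(Y).

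It remains to prove the second adjunction. For F ∈ 𝒞, put

$$F'=\mathrm{Cone}(\Phi\Psi F\to F).$$

Then ΨF′ = 0. Also [𝒟,F′] = 0, since this vanishing holds for F and on the whole image of Φ. So F′ is null.

By Lemma 4(ii), RHom(F′,ΦM) = 0 for every M ∈ Perf(Y). Consequently

$$\mathrm{RHom}(F,\Phi M)\cong\mathrm{RHom}(\Phi\Psi F,\Phi M)\cong\mathrm{RHom}(\Psi F,M),$$

naturally in F and M.

### Part 2

Apply the same construction over P°. The preimage Y° of P° in Y is smooth. So for F ∈ 𝒞_{P°}, the object ΨF is perfect. The cone F′ above is then perfect and null.

The map π is flat. By base change, the restriction of F′ to each fibre X_p satisfies the hypothesis of Proposition 5, and so vanishes. Nakayama's lemma gives F′ = 0. Thus both the unit and the counit are isomorphisms over P°.

### Part 3

Base changing part 2 to ℙ(L) ⊂ P° gives 𝒞_{ℙ(L)} ≃ Perf(Y_L), with ℰ corresponding to 𝒪. Here the expected dimension of Y_L ensures that the derived fibre product is the ordinary one.

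It remains to identify the blocks in (2). The only nonzero 𝔞_k are 𝔞_{d−1} = ⟨𝕃_ℬQ⟩ and 𝔞_{m−1} = ℬ. The functor α\* kills ℬ(1),…,ℬ(d), so

$$\alpha^*\big((\mathbb L_{\mathcal B}Q)(d)\big)=\alpha^*(Q(d))=\alpha^*(R_d)=Q[e].$$

Hence 𝔞′_{d−1} = ⟨Q⟩.

Since ℙ(L) avoids Σ, we have l ≤ codim Σ ≤ m. For k ≥ N−l, it follows that N−k−2 < m−1. Therefore 𝒞ᵏ = ⟨ℰ⟩ for N−l ≤ k ≤ N−d−1, and 𝒞ᵏ = 0 for k ≥ N−d. Substituting into (2) gives the stated decomposition. ∎

### Proof of the Corollary

A general quartic in six variables is a linear section of the Spin₁₂-invariant quartic [A, Theorem 1]. A general cubic in nine variables is a linear section of the Cartan cubic [IM1]. These are dominance statements, so we may take L general. Then ℙ(L) avoids Σ, and X_L and Y_L are smooth of the expected dimensions.

Part 3 with l = 6 in row 2 gives (a), and with l = 9 in row 3 it gives (b). For (c), take l = 1 in rows 1 and 2. Then Y_L consists of two reduced points, and the remaining blocks contain 16 and 28 exceptional objects, respectively. ∎

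## 7. Two remarks

**Recovering Abuaf's matrix.** On Gr(3,6), with tautological bundle U, one has ℬ = ⟨𝒪, U\*, ∧²U\*⟩, and Q is the Schur functor S^{2,1}U\*. Fonarev's staircase complex [F] reads

$$0\to Q(-1)\to\mathbb C^6\otimes U^*\to\mathbb C^{20}\otimes\mathcal O(1)\to\mathbb C^6\otimes\wedge^2U^*(1)\to Q(1)\to0 .$$

It shows directly that R₂ ≅ Q[3], in agreement with Lemma 1.

It also identifies R₁[−2] with the cokernel of the first map, so RHom(∧²U\*,R₁) = 0. Hence

$$[\wedge^2U^*,\mathcal E]=\mathrm{RHom}(\wedge^2U^*,Q)\otimes\mathcal O_P=\mathbb C^6\otimes\mathcal O_P .$$

On this bundle, t acts as an equivariant 6×6 matrix of quadrics with square cq ≠ 0. The representation S²(∧³ℂ⁶) is the sum of 𝔰𝔩₆ and an irreducible representation of dimension 175. By Schur's lemma, this matrix is the Sato–Kimura matrix used in [A], up to scale and duality.

**The Freudenthal variety.** For E₇/P₇ one has n = 27, m = 18 and δ = 4. A decomposition (1) with d = 2 is expected [BFS], but I do not prove that it exists. If it does, the proof above applies unchanged, since m−2 = 16 is coprime to 3, ε = 0 and κ = 7. The dual is then a weakly crepant categorical resolution of the quartic double cover of ℙ⁵⁵.
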